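\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E\,}\newcommand{\e}{\varepsilon}\newcommand{\la}{\lambda}
\newcommand{\D}{\mathcal D}\newcommand{\T}{\mathcal T}\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}\newcommand{\Hau}{\mathcal H}
\newcommand{\Fav}{\operatorname{Fav}}\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}\newcommand{\Err}{\operatorname{Err}}
\newtheorem{theorem}{Theorem}\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\begin{document}

\title[Projections of Cantor sets in every dimension]{The sharp power law for projections of Cantor sets in every dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
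Let $E\subset\R^d$ be an Ahlfors regular, uniformly disconnected set of integer dimension $k<d$, for instance a strongly separated self-similar set. By the Besicovitch--Federer theorem, the average volume of the $k$-dimensional projections of the $2^{-n}$-neighborhood of $E$ tends to zero. By an estimate of Mattila it is at least $c/n$. We prove that it equals $n^{-1+o(1)}$ for all $1\le k<d$. The proof uses no self-similarity, no product structure and nothing special to the plane. It combines an additive energy estimate, a martingale count of overlaps, and a conservation of mass argument that compares nearby projections.
\end{abstract}
\maketitle

\section{{\bf Introduction}}

Fix integers $1\le k<d$. The {\bf Favard measure} of a compact set $F\subset\R^d$ is the average volume of its $k$-dimensional orthogonal projections,
\[
\Fav_k(F)=\int_{G(d,k)}|P_VF|\,dV,
\]
where $dV$ is the invariant probability measure on the Grassmannian. For subsets of the unit ball this is, up to a constant factor, the probability that a random affine plane of dimension $d-k$ meets $F$. When $k=d-1$, that plane is Buffon's needle thrown in $\R^d$.

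We study $\Fav_k$ for Cantor sets of dimension exactly $k$. A compact set $E$ is \emph{$k$-regular} if it is the support of a measure $\mu$ with $\mu(B(z,r))\asymp r^k$ for $z\in E$ and $0<r\le\diam E$. It is \emph{uniformly disconnected} \cite{DS} if there is a constant $C$ such that
\[
|z_0-z_N|\le C\max_i|z_i-z_{i+1}|
\]
for every finite sequence of points of $E$. Every strongly separated self-similar set of dimension $k$ has both properties, whatever its rotations and contraction ratios, and so do its bi-Lipschitz images. Examples are the four-corner set, its Cartesian powers, and the eight-corner sets in $\R^3$ with ratios $1/8$ (for $k=1$) and $1/\sqrt8$ (for $k=2$).

Let $E_n$ be the closed $2^{-n}$-neighborhood of such a set. The Besicovitch--Federer theorem \cite[Theorem 18.1]{M95} shows that $\Fav_k(E_n)\to0$, and the problem is to find the rate. Mattila \cite{M90} proved the lower bound $c/n$. For the four-corner set, Peres and Solomyak \cite{PS} gave the first explicit upper bound, and Nazarov, Peres and Volberg \cite{NPV} obtained $n^{-1/6+\e}$. Their method was extended to other planar sets without rotations in \cite{LZ,BoV,BLV,LM}. Marshall \cite{Ma} raised the exponent to $1/5$ and proved the first power laws in $\R^d$, for $k=1$ and certain rational product sets. Jia, Mangiapanello, Marshall and Risner \cite{JMMR} constructed, for each exponent below $1$, a planar self-similar set that achieves it, and lifted these sets to higher dimensions by multiplying them by cubes. The order $1/n$ is known for random planar constructions \cite{PS,CSS}. The bounds available for general planar sets \cite{T,Da} are far weaker than a power of $n$.

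Our main result is that Mattila's exponent is the correct one in every dimension and codimension.

\begin{theorem}\label{main}
Let $1\le k<d$, and let $E\subset\R^d$ be $k$-regular and uniformly disconnected. For every $\e>0$ there are $c,C>0$ such that
\[
c\,n^{-1}\le\Fav_k(E_n)\le C\,n^{\e-1}\qquad\text{for all }n\ge1.
\]
\end{theorem}

\noindent{\bf Remarks.}
\begin{itemize}
\item If $\diam E=1$, the constants depend only on $d$, $\e$ and the constants in the two hypotheses.
\item The factor $n^\e$ cannot be dropped in general: Bateman and Volberg \cite{BV} proved the lower bound $c\,n^{-1}\log n$ for the four-corner set. We do not determine the true size of this factor.
\item Some hypothesis beyond regularity is needed, since a $k$-dimensional disk is regular. Our proof does not cover connected unrectifiable sets such as the Sierpi\'nski tetrahedron.
\item Let $\gamma_k$ be the capacity associated with the Riesz kernel $z/|z|^{k+1}$. By \cite{ENV}, $\gamma_k(F)\gtrsim\Omega^{-1/2}$ whenever $F$ carries a probability measure $\sigma$ with $\int_0^\infty\sigma(B(z,r))^2r^{-2k-1}dr\le\Omega$ for all $z$. Smoothing $\mu$ at scale $2^{-n}$ gives $\gamma_k(E_n)\gtrsim n^{-1/2}$, so $\Fav_k(E_n)\lesssim\gamma_k(E_n)^{2-\e}$. For these sets, this is stronger than the quantitative form of Vitushkin's conjecture (see \cite{CT}) and its analogue in $\R^d$. The conjecture for arbitrary compact sets remains open.
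\end{itemize}

\medskip

The proof estimates the part of $E$ over which the multiplicity of the projection stays below a level $K$. In Section \ref{fourier} we show that the fine details of two distant pieces of a projection are nearly uncorrelated, so that their overlap cannot be undone at smaller scales. In Section \ref{geom} we show that the part of $E$ which looks like a Lipschitz graph through $M$ generations has average mass at most about $1/M$. In Section \ref{comb} we count overlaps and find that points of multiplicity at most $K$ mostly lie on such graphs, with $M$ close to $n/K$.

Stopping at a given multiplicity goes back to \cite{PS,NPV}. Lemma \ref{energy} follows the scheme of Dyatlov and Zahl \cite{DZ} and Cladek and Tao \cite{ClT}, whose theorems concern non-integer dimensions. The passage from few overlaps to Lipschitz graphs is in the spirit of \cite{MO}, and nearby directions are compared, in other ways, in \cite{O,Da}. In Section \ref{comb} we also use the standard device of charging a merger in a tree to the lighter branch.

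\medskip

We now fix the notation. Scale $E$ so that $\diam E=1$. Two points belong to the same \emph{cluster of generation $j$} if they are joined by a chain in $E$ with steps at most $2^{-j}$. The families $\D_j$ of clusters are nested finite partitions of $E$, with $\D_0=\{E\}$. For distinct $Q,Q'\in\D_j$,
\begin{equation}\label{cl}
\diam Q\le C_02^{-j},\qquad \dist(Q,Q')\ge2^{-j},\qquad C_0^{-1}\le2^{jk}\mu(Q)\le C_0.
\end{equation}
Only \eqref{cl} will be used. It passes, with the same $C_0$, to the \emph{blow-up} $2^jQ$ of any $Q\in\D_j$, with the measure multiplied by $2^{jk}$. Let $Q_j(z)$ be the cluster of generation $j$ containing $z$. Put $\rho(z,z')=2^{-j}$, where $j$ is the last generation with $Q_j(z)=Q_j(z')$. Then $\rho$ is an ultrametric, and
\begin{equation}\label{ultra}
\tfrac12\rho(z,z')\le|z-z'|\le C_0\rho(z,z').
\end{equation}
The constants hidden in $\lesssim$ and $\asymp$ depend only on $d$, $C_0$, $\e$ and, in Section \ref{geom}, on $\alpha$. We always assume that $\e$ is small and $n$ is large.

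Put $m=d-k$ and write $z=(x,y)\in\R^k\times\R^m$. Let $\T$ be the set of $k\times m$ matrices with entries in $[-1,1]$, with normalized Lebesgue measure, and let $\pi_Tz=x-Ty$. After a permutation of the coordinates, each $P_V$ has the same kernel as some $\pi_T$, and the two maps give comparable volumes. So it suffices to average $|\pi_TE_n|$ over $\T$. We have
\begin{equation}\label{trans}
|\{T\in\T:|\pi_Tz|\le r\}|\lesssim(r/|z|)^k.
\end{equation}
Indeed, if $r\ll|z|$ and this set is not empty, then $|y|\asymp|z|$, and $Ty$ has density $\lesssim|y|^{-k}$.

Let $\pi z=\pi_Tz+u$, where $u$ is uniform in $[0,1]^k$, and let $\E$ denote the average over $(T,u)$. A \emph{cell of generation $j$} is a dyadic cube in $\R^k$ of side $2^{-j}$, and $I_j(a)$ is the one containing $a$. For $F\subset E$ put
\[
f_{F,j}(a)=2^{jk}\mu\{z\in F:\pi z\in I_j(a)\},\qquad \Delta_jf_F=f_{F,j+1}-f_{F,j},
\]
and $f_j=f_{E,j}$. For each $F$ these functions form a martingale. By \eqref{trans},
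\begin{equation}\label{L2}
\E\int f_n^2\lesssim\iint\min(2^{nk},|z-z'|^{-k})\,d\mu\,d\mu\lesssim n.
\end{equation}
Since $|\{f_n>0\}|\lesssim|\pi E_n|$, the Cauchy--Schwarz inequality gives the lower bound in Theorem \ref{main}. In the other direction, each cluster of generation $n$ projects into boundedly many cells of generation $n$. On one of them $f_n\ge c_1$, where $c_1>0$ is a constant. So it remains to prove that
\begin{equation}\label{goal}
\E|\{f_n\ge c_1\}|\lesssim n^{\e-1}.
\end{equation}

\section{Fourier-analytic part.}\label{fourier}

\begin{lemma}\label{energy}
There is $\beta\in(0,1]$, depending only on $d$ and $C_0$, such that for all $\Lambda\ge1$,
\[
\int_\T\int_{|\xi|\ge\Lambda}|\widehat{\pi_T\mu}(\xi)|^4\,d\xi\,dT\lesssim\Lambda^{-\beta}.
\]
\end{lemma}

\begin{proof}
For a finite set $X\subset\Z^d$, let $\mathcal E(X)$ be the number of solutions of $x_1+x_2=x_3+x_4$ in $X$. We use the following consequence of the theorems of Balog--Szemer\'edi, Freiman and Szemer\'edi \cite{BS,TV}: given $c>0$ and $r$, every sufficiently large $X$ with $\mathcal E(X)\ge c|X|^3$ contains an arithmetic progression of $r$ distinct terms.

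Call $(Q_1,\dots,Q_4)\in\D_j^4$ \emph{additive} if $\dist(Q_1+Q_2,Q_3+Q_4)\le2^{-j}$. The ancestors of an additive quadruple again form an additive quadruple. We claim that, for a large constant $N$, any quadruple of generation $j$ has at most $\frac122^{3kN}$ additive quadruples of descendants in generation $j+N$.

Pick a point in each descendant of $Q_i$, multiply it by $2\sqrt d\,2^{j+N}$, and round it to $\Z^d$. This gives a set $X_i$ of $\asymp2^{kN}$ distinct points. Each additive quadruple yields a solution of $|x_1+x_2-x_3-x_4|\lesssim1$. By H\"older's inequality on the torus, the number of these solutions is $\lesssim\max_i\mathcal E(X_i)$. A long progression in $X_i$ would give a chain in $E$ whose ends are much farther apart than any two consecutive points, which \eqref{ultra} forbids. Hence $\mathcal E(X_i)=o(2^{3kN})$ as $N\to\infty$, and the claim follows.

By induction, generation $lN$ has at most $2^{-l}2^{3klN}$ additive quadruples. With $\beta=1/N$, this gives
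\[
\mu^4\{|z_1+z_2-z_3-z_4|\le r\}\lesssim r^{k+\beta}.
\]
Integrating $|\widehat\mu|^4$ against a nonnegative bump function with Fourier support in $B(0,1/\Lambda)$, we get $\int_{|\zeta|\lesssim\Lambda}|\widehat\mu|^4\lesssim\Lambda^{m-\beta}$. Now $\widehat{\pi_T\mu}(\xi)=\widehat\mu(\xi,-T^*\xi)$, and for fixed $\xi$ the vector $T^*\xi$ has density $\lesssim|\xi|^{-m}$. So the shell $\Lambda\le|\xi|\le2\Lambda$ contributes $\lesssim\Lambda^{-\beta}$. It remains to sum over dyadic shells.
\end{proof}

We now apply this to two distant pieces of $E$. It will be important that one of the two pieces may be truncated. Let $K\ge1$, let $L$ be a large integer, and put $H=(k+2)L$. For a cluster $p$ and a generation $j$, define
\begin{equation}\label{bp}
b_p=\min(1,K/f_{p,j})\,\Delta_jf_p.
\end{equation}
This function is bounded by $2^kK$. It is constant on cells of generation $j+1$ and has mean zero on cells of generation $j$.

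\begin{lemma}\label{freeze}
Let $j\ge i+H+L$ and $q\in\D_{j-L}$, and let $Q_i\in\D_i$ and $Q_{i+1}\in\D_{i+1}$ contain $q$. For a cluster $p\in\D_{i+H}$ contained in $Q_i\setminus Q_{i+1}$ and a cell $I$ of generation $j-L$, put
\[
X_{p,I}=\int_Ib_p\,\Delta_jf_q=\int_q(b_p1_I)(\pi z)\,d\mu(z).
\]
Then
\[
\E\sum_I\max_p|X_{p,I}|\lesssim K2^{-\beta L/8}\mu(q).
\]
\end{lemma}

\begin{proof}
Put $\ell=2^{L-j}$, so that $\mu(q)\asymp\ell^k$ and $\ell\le2^{-i-H}$. Mark points $z_p\in p$ and $z_q\in q$. Divide $\T$ into boxes $\tau$ of side $2^i\ell$. Within one box, the projections of $p$ and $q$ nearly keep their shapes while one slides past the other.

Let $\sigma_T$ be the image of $\mu|_q$ under $z\mapsto\pi_T(z-z_q)$, and put
\[
\Theta(T)=\ell^k\mu(q)^{-4}\int_{|\xi|\ge2^{L/2}/\ell}|\widehat\sigma_T(\xi)|^4\,d\xi.
\]
Lemma \ref{energy}, applied to the blow-up of $q$, gives $\int\Theta\,dT\lesssim2^{-\beta L/2}$. In each box choose a point $T_\tau$ at which $\Theta$ is at most its mean over the box.

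We first fix the shapes. For $T\in\tau$, define $\tilde\pi z=\pi z_p+\pi_{T_\tau}(z-z_p)$ on each $p$, and define $\tilde\pi$ on $q$ in the same way using $z_q$. Then $|\tilde\pi z-\pi z|\lesssim2^{-H}\ell$. Let $\tilde b_p$ and $\tilde X_{p,I}$ be defined with $\tilde\pi$ in place of $\pi$. Call $z$ \emph{displaced} if $\pi z$ and $\tilde\pi z$ lie in different cells of generation $j+1$. For fixed $z$ and $T$, this has probability $\lesssim2^{L-H}$ with respect to $u$.

On each cell of generation $j$, the values of $b_p$ are Lipschitz functions of the values of $f_{p,j+1}$, with a constant depending only on $k$. Also $f_{q,j+1}\lesssim2^{kL}$, and only the boundedly many cells $I$ within distance $C\ell$ of $\pi z_q$ matter. Therefore
\begin{multline*}
\sum_I\max_p|X_{p,I}-\tilde X_{p,I}|\lesssim K\mu\{z\in q:z\text{ is displaced}\}\\
+2^{kL}\mu\{z\in Q_i\setminus Q_{i+1}:z\text{ is displaced},\ |\pi_T(z-z_q)|\le C\ell\}.
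\end{multline*}
By \eqref{trans}, the expectation of the right side is $\lesssim(K+2^{kL})2^{L-H}\mu(q)\lesssim K2^{-L}\mu(q)$.

It remains to estimate $\tilde X$. Say that $p$ is \emph{present} in $\tau$ if $\tilde X_{p,I}\ne0$ for some $I$, some $u$ and some $T\in\tau$. In that case $|\pi_T(z_p-z_q)|\lesssim2^{-i-H}$ for all $T\in\tau$. There are $\lesssim2^{kH}$ clusters $p$, so by \eqref{trans} the number $N_\tau$ of those present has mean $\lesssim1$ over the boxes.

If $p$ is present, then $|z_p-z_q|\ge2^{-i-1}$ forces $|y_p-y_q|\asymp2^{-i}$. So, for $T$ uniform in $\tau$, the vector $\pi z_q-\pi z_p$ has density $\lesssim\ell^{-k}$ and ranges over a set of diameter $\lesssim\ell$. It is independent of $\pi z_p$ modulo $\Z^k$, and $\tilde b_p$ depends only on $\pi z_p$. By Plancherel's theorem,
\[
\E\Bigl[\sum_I|\tilde X_{p,I}|^2\Bigm|T\in\tau\Bigr]\lesssim\ell^{-k}\sup_b\int|\widehat b|^2\,|\widehat\sigma_{T_\tau}|^2.
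\]
Here $b$ ranges over functions supported in one cell of side $\ell$, bounded by $2^kK$, and with mean zero on cells of generation $j$.

Poincar\'e's inequality gives $\|b\|_{\dot H^{-1}}\lesssim2^{-j}\|b\|_2$. So the frequencies $|\xi|\le2^{L/2}/\ell$ contribute $\lesssim2^{-L}K^2\ell^k\mu(q)^2$ to the integral. Since $\|\widehat b\|_4^2\lesssim\|b\|_1\|b\|_2\lesssim K^2\ell^{3k/2}$, the other frequencies contribute $\lesssim K^2\ell^k\mu(q)^2\Theta(T_\tau)^{1/2}$. Bounding the maximum over $p$ by a sum of squares, we obtain
\[
\E\Bigl[\sum_I\max_p|\tilde X_{p,I}|\Bigm|T\in\tau\Bigr]\lesssim K\mu(q)\,N_\tau^{1/2}\bigl(2^{-L}+\Theta(T_\tau)^{1/2}\bigr)^{1/2}.
\]
Now average over $\tau$ and use the Cauchy--Schwarz inequality.
\end{proof}

\section{Geometric part.}\label{geom}

The aim of this section is the following estimate.

\begin{prop}\label{graph}
Let $\alpha\ge1$ and $1\le M\le n$. Let $G_T\subset E$, $T\in\T$, be a measurable family of sets such that
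\[
|z-z'|\le n^\alpha\bigl(|\pi_T(z-z')|+2^{-M}\bigr)\qquad\text{for }z,z'\in G_T.
\]
Then $\int_\T\mu(G_T)\,dT\lesssim n^{7\e}/M$.
\end{prop}

Put $P=\lceil(\alpha+1)\log_2n\rceil$ and $t=2^{-P}$. Let $\varphi$ be the convolution of the uniform probability densities on the cubes in $\R^k$ centered at the origin with sides $t^4,t^7,t^{10},\dots$. It vanishes outside $[-t^4,t^4]^k$. We call $T$ a \emph{$\la$-tiling direction} for $E$ if there is a union $G$ of clusters of generation $4P$ such that
\begin{equation}\label{til1}
\mu(E\setminus G)\le\la,\qquad|z-z'|\le C_1n^\alpha\bigl(|\pi_T(z-z')|+t^4\bigr)\ \text{ for }z,z'\in G,
\end{equation}
and the function $F=(1+\pi_T(\mu|_G)*\varphi)^{1/2}$ satisfies
\begin{equation}\label{til2}
\int(F(a+s)-F(a))^2\,da\le\la\qquad\text{for }|s|_\infty\le t/2.
\end{equation}
Here $C_1$ is the constant in \eqref{lipj} below. In words, almost all of $E$ is a graph, and it projects with almost locally constant density.

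\begin{lemma}\label{tiling}
If $\la\ge1/n$, the set of $\la$-tiling directions has measure $\lesssim n^{6\e}\la$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{graph}, assuming Lemma \ref{tiling}]
We may assume that $M\ge n^\e$. Let $G_{T,j}$ be the union of the clusters of generation $j$ that meet $G_T$ in positive measure. These sets decrease with $j$, and for $j\le M$,
\begin{equation}\label{lipj}
|z-z'|\le C_1n^\alpha\bigl(|\pi_T(z-z')|+2^{-j}\bigr)\qquad\text{for }z,z'\in G_{T,j}.
\end{equation}
Put $v_j=\int\mu(G_{T,j})\,dT$. If $v_M\le1/n$ we are done. Otherwise there is an interval $[j',j'']\subset[0,M]$ of length $\gtrsim M/\log n$ with $v_{j'}\le2v_{j''}$. It suffices to bound $v=v_{j''}$.

Put $j_l=j'+3Pl$, and consider the $\gtrsim M/\log^2n$ indices $l\ge0$ with $j_l+4P\le j''$. Let $\mu_l$ be the restriction of $\mu$ to $G_{T,j_l+4P}$. Let $\varphi_l$ be the convolution of the uniform densities on the centered cubes with sides $t2^{-j_l},t2^{-j_{l+1}},\dots$. With $\Phi(x)=(1+x)\log(1+x)$, put
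\[
\Gamma_l=\int\Phi(\pi_T\mu_l*\varphi_{l+1})-\int\Phi(\pi_T\mu_l*\varphi_l).
\]
This is nonnegative by Jensen's inequality. By \eqref{lipj} both densities are $\lesssim n^{\alpha k}$, and $0\le\Phi'\lesssim\log n$ in this range. Replacing $\mu_l$ by $\mu_{l+1}$ therefore changes the first integral by $\lesssim\log n$ times the lost mass. Telescoping gives $\sum_l\Gamma_l\lesssim\mu(G_{T,j'})\log n$. Also $\sum_l\mu(G_{T,j_l}\setminus G_{T,j_l+4P})\le2\mu(G_{T,j'})$. Hence some $l$ satisfies
\[
\int_\T\bigl[\Gamma_l+\mu(G_{T,j_l}\setminus G_{T,j_l+4P})\bigr]dT\lesssim\frac{v\log^3n}M.
\]

By \eqref{lipj}, the smoothed projections of $\mu_l|_B$, for different $B\in\D_{j_l}$, have disjoint supports. So $\Gamma_l$ is the sum of the analogous quantities $\Gamma_{l,B}$. By Markov's inequality, the pairs $(T,B)$ with $B\subset G_{T,j_l}$ and
\[
\Gamma_{l,B}+\mu(B\setminus G_{T,j_l+4P})\le C\,\frac{\log^3n}M\,\mu(B)
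\]
have total mass at least $v/2$.

Take such a pair and blow $B$ up. Then $\varphi_{l+1}$ becomes $\varphi$, and $\varphi_l$ becomes the average of the translates of $\varphi$ over a cube of side $t$. Let $F$ be as in \eqref{til2}, and let $\bar F$ be the same function with $\varphi$ replaced by this average. The inequality
\[
\Phi(x)-\Phi(x')-\Phi'(x')(x-x')\ge(\sqrt{1+x}-\sqrt{1+x'})^2
\]
shows that the mean of $\|F(\cdot-s)-\bar F\|_2^2$ over $s$ in the cube is $\lesssim\Gamma_{l,B}/\mu(B)$. The cube overlaps each of its translates by $|s|_\infty\le t/2$ in a fixed proportion, so \eqref{til2} follows from the triangle inequality. Thus $T$ is a $\la$-tiling direction for the blow-up of $B$, with $\la\asymp M^{-1}\log^3n$. Lemma \ref{tiling} gives $v\lesssim n^{6\e}\la$.
\end{proof}

The rest of the section proves Lemma \ref{tiling}. All choices below can be made in a Borel way. Put
\[
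\la_1=C\la\log n,\qquad A=\lceil n^\e\rceil,\qquad W=[-10,10]^k.
\]
We may assume that $\la_1$ is small.

\medskip\noindent{\bf Choice of a window.}
Let $T$ be a $\la$-tiling direction. Write $g=\pi_T(\mu|_G)*\varphi$ and $g_*=\pi_T(\mu|_{E\setminus G})*\varphi$. Consider the widths $w=22^{-r}t/100$ with $1\le r\le P/5$. They are all $\gtrsim t^2$. For $z_0\in E$ and $a_0=\pi_Tz_0$, put
\[
\mathfrak m=\pi_T\mu\bigl(a_0+w[-\tfrac12,\tfrac12]^k\bigr),\qquad
\Err=\min_c\int_{a_0+wW}\bigl[(F-c)^2+g_*\bigr].
\]
Note that $\mathfrak m\gtrsim w^k$. The quantity $\Err$ is bounded by a constant times the integral over $a_0+wW$ of the function
\[
g_*(a)+w^{-k}\int_{|s|_\infty\le20w}(F(a+s)-F(a))^2\,ds,
\]
whose total integral is $\lesssim\la$. For each $a$, the integral of $1/\mathfrak m$ over the points $z_0$ with $a\in a_0+wW$ is $\lesssim1$, as one sees by cutting $a+wW$ into cubes of side $w/2$. Hence $\int(\Err/\mathfrak m)\,d\mu(z_0)\lesssim\la$. So at least half of the points $z_0$, in measure, satisfy $\Err\le\la_1\mathfrak m$ for all our widths.

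Take such a point. Let $\varrho(w)$ be the largest value of $\rho(z,z_0)$ over $z\in E$ with $|\pi_T(z-z_0)|_\infty\le w/2$. By \eqref{cl}, $w\lesssim\varrho(w)\le1$. The product of the ratios $\varrho(22w)/\varrho(w)$ over our $\asymp P$ widths is $\lesssim4^P$, so one of these ratios is $\lesssim1$. Fix that width. Let $Q=Q_j(z_0)$, where $2^{-j}=\varrho(22w)$, and put $R=C_02^{-j}$. Then $R\gtrsim w$, and:
\begin{enumerate}
\item[(i)] $\Err\le\la_1\mathfrak m$;
\item[(ii)] every $z\in E$ with $|\pi_T(z-z_0)|_\infty\le11w$ belongs to $Q$;
\item[(iii)] some $z_1\in E$ with $|\pi_T(z_1-z_0)|_\infty\le w/2$ has $\rho(z_0,z_1)\gtrsim R$.
\end{enumerate}
We say that a $\la$-tiling direction with these properties \emph{fits} $(z_0,w,Q)$. For each $z_0$ there are $\lesssim\log^2n$ possible pairs $(w,Q)$. By Fubini's theorem it suffices to show that the directions fitting one given triple have measure $\lesssim A^5\la_1\log n$.

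Fix the triple. Give $(z,s)$ the measure $w^{-k}\mu|_Q\times\varphi$, and call
\[
a=\frac{\pi_T(z-z_0)+s}w\qquad\text{and}\qquad\bar y=\frac{y-y_0}R
\]
the \emph{position} and the \emph{height}. Thus $|\bar y|\le1$. Let $f$ be the density of the position, and let $f_*$ be the part of $f$ coming from $Q\setminus G$. By (ii), $f(a)=(g+g_*)(a_0+wa)$ on $W$.

Suppose that $T$ fits, and write the optimal $c$ in $\Err$ as $\sqrt{1+\kappa}$. We have $|g-\kappa|\le(F-c)^2+2c|F-c|$. Together with (i) and the smallness of $\la_1$, this shows that
\[
1\lesssim w^{-k}\mathfrak m\lesssim\kappa\asymp\int_Wf.
\]
With $\Upsilon(x)=\min(|x|,x^2)$, it follows that
\begin{equation}\label{const}
\int_W\Upsilon(f/\kappa-1)\lesssim\la_1,\qquad\int_Wf_*\lesssim\kappa\la_1.
\end{equation}

Divide $\T$ into boxes $\tau$ of side $\asymp w/R$. Let $\G$ be the set of fitting $T\in\tau$ with $\kappa_0\le\kappa<2\kappa_0$, where $\kappa_0$ is a power of $2$. We shall prove that
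\begin{equation}\label{box}
|\G|\lesssim A^5\kappa_0\la_1|\tau|.
\end{equation}
This is enough. Indeed, if $\G$ is not empty, then $\kappa_0\lesssim w^{-k}\mu\{z\in Q:|\pi_T(z-z_0)|\le Cw\}$ for every $T\in\tau$. By \eqref{trans}, the integral of the right side over $\T$ is $\lesssim\log n$. In proving \eqref{box} we may assume that $\kappa_0\la_1$ is small.

\medskip\noindent{\bf The height function.}
Let $T\in\G$. Say that $z$ \emph{lies over} $a$ if $|\pi_T(z-z_0)-wa|_\infty\le t^4$. Let $W^*$ be the set of $a\in W$ over which some point of $G$ lies, and let $Z(a)$ be such a point. Put $Z(a)=z_0$ for the other $a\in W$. Let $Y(a)$ be the height of $Z(a)$, and put
\[
\rho_*(a,a')=\rho(Z(a),Z(a'))/R,
\]
so that $|Y(a)-Y(a')|\lesssim\rho_*(a,a')\le1$.

Off $W^*$ we have $f=f_*$, so $|W\setminus W^*|\lesssim\la_1$ by \eqref{const}. By \eqref{til1}, all points of $G$ over $a$ are within $Cn^\alpha t^4\le R/n$ of $Z(a)$. Let $r(a)$ be $f(a)$ times the conditional mean of $|\bar y-Y(a)|$ given the position $a$. Then
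\begin{equation}\label{mono}
\int_Wr\lesssim\kappa\la_1.
\end{equation}

Put $\delta_l=A^{-l}$. Let $W_0=[-1,1]^k$ and $W_{l+1}=W_l+[-2\delta_l,2\delta_l]^k$. All these cubes lie in $[-5,5]^k$. For a coordinate vector $e\in\R^k$, define
\[
\omega_l=\sup_{|s|\le2\delta_l}\int_{W_l}\rho_*(a,a+se)^2\,da.
\]
Since $\rho$ is an ultrametric, $\rho^2$ satisfies the triangle inequality. Cutting a shift into $A$ equal steps therefore gives
\begin{equation}\label{sub}
\omega_{l-1}\le A\,\omega_l.
\end{equation}
For a smooth height function one would have $A^2$ here. The first power is the source of the exponent $1$ in Theorem \ref{main}.

Let $l_*=\lceil(\alpha+1)/\e\rceil$. We check that, for a suitable $e$,
\begin{equation}\label{ends}
\omega_0\gtrsim1/\kappa,\qquad\omega_0\gtrsim(w/R)^2,\qquad\omega_{l_*}\lesssim\la_1.
\end{equation}
On $W^*$ we have $\rho_*(a,a+2e)\gtrsim w/R$ and, by \eqref{til1}, $\rho_*(a,a')\lesssim n^\alpha(|a-a'|+t^2)$. This gives the last two bounds for every $e$.

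For the first bound, take clusters $q_0\ni z_0$ and $q_1\ni z_1$ of size $c'w$, where $c'$ is a small constant. Let $S_i\subset W_0$ be the set of positions over which some point of $G\cap q_i$ lies. By \eqref{const} and the smallness of $\kappa\la_1$, we have $\int_{S_i}f\gtrsim1$, and hence $|S_i|\gtrsim1/\kappa$. For $a\in S_i$ we have $\rho(Z(a),z_i)<\rho(z_0,z_1)$. So, by (iii) and the ultrametric inequality, every $a'$ is at $\rho_*$-distance $\gtrsim1$ from all of $S_0$ or from all of $S_1$. Thus $\iint_{W_0\times W_0}\rho_*^2\gtrsim1/\kappa$. Passing from $a$ to $a'$ one coordinate at a time, we find $e$ with $\omega_0\gtrsim1/\kappa$. We fix this $e$.

\medskip\noindent{\bf Conservation of mass.}
When $T$ changes, each point moves with a speed given by its height. If the density is nearly constant both before and after, then the flux of mass is nearly constant, and so is the height. The next claim makes this precise.

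\begin{claim}\label{flux}
Let $\eta\in\R^m$ be a unit vector, $l\ge2$ and $\delta_{l+1}<\delta\le\delta_l$. If both $T$ and $T'=T+\delta\frac wR\,e\eta^*$ belong to $\G$, then for $|s|\le2\delta_{l-1}$,
\[
\int_{W_{l-1}}|\eta\cdot(Y(a+se)-Y(a))|^2\,da\lesssim\omega_l+A^4\la_1.
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{flux}]
Let $f'$ and $\kappa'\asymp\kappa$ correspond to $T'$. Passing from $T$ to $T'$ moves the position from $a$ to $a-\delta(\eta\cdot\bar y)e$. This preserves the lines parallel to $e$. So, by Fubini's theorem, we can work on one such line, with coordinate $\theta$. Put $U=\eta\cdot Y$.

Let $\Psi$ be $0$ on $(-\infty,-1]$, $1$ on $[1,\infty)$, and linear in between. Define the flux through the point $b$ by
\[
J(b)=\frac1\delta\int\Bigl[\Psi\Bigl(\frac{\theta-b}\delta\Bigr)-\Psi\Bigl(\frac{\theta-b}\delta-\eta\cdot\bar y\Bigr)\Bigr],
\]
where the integral is over the joint distribution of position and height on our line. The integrand is bounded by $1$, is $1$-Lipschitz in $\bar y$, and vanishes for $|\theta-b|>2\delta$. If the density were $\kappa$ and the height were $Y(b)$ throughout, the flux would be exactly $\kappa U(b)$. Hence
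\[
|J(b)-\kappa U(b)|\le\kappa O(b)+\frac1\delta\int_{|\theta-b|\le2\delta}\bigl(|f-\kappa|+r\bigr)\,d\theta,
\]
where $O(b)=\delta^{-1}\int_{|\theta-b|\le2\delta}|U(\theta)-U(b)|\,d\theta$. On the other hand,
\[
J(b)-J(b+s)=\frac1\delta\int\Bigl[\Psi\Bigl(\frac{\theta-b}\delta\Bigr)-\Psi\Bigl(\frac{\theta-b-s}\delta\Bigr)\Bigr](f-f')\,d\theta,
\]
and the function in brackets has integral $s$. Put
\[
\sigma=\frac{\kappa-\kappa'}{\kappa\delta},\qquad\mathcal R=\frac{|f-\kappa|+|f'-\kappa'|+r}\kappa.
\]
Combining the two formulas for $J$, we get
\begin{equation}\label{pt}
|U(b)-U(b+s)-\sigma s|\lesssim O(b)+O(b+s)+\frac1\delta\int_{|\theta-b|\le|s|+2\delta}\mathcal R\,d\theta.
\end{equation}
By \eqref{const} and \eqref{mono}, $\mathcal R=\mathcal R_1+\mathcal R_2$ with nonnegative terms satisfying $\int_W(\mathcal R_1+\mathcal R_2^2)\lesssim\la_1$. Also $\int_{W_l}O^2\lesssim\omega_l$.

First take $s=2$ in \eqref{pt} and integrate over $W_0$. This gives $\sigma^2\lesssim\omega_0+\omega_l+\la_1/\delta^2$.

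Now let $|s|\le2\delta_{l-1}$, so that $|s|/\delta\le2A^2$. By \eqref{sub} and $l\ge2$,
\begin{equation}\label{slope}
s^2\omega_0\le4A^{2-l}\omega_l\lesssim\omega_l.
\end{equation}
Hence $\sigma^2s^2\lesssim\omega_l+A^4\la_1$. Square \eqref{pt} and integrate over $W_{l-1}$. Since $|U|\le1$, the term containing $\mathcal R_1$ need not be squared, and it contributes $\lesssim A^2\la_1$. The term containing $\mathcal R_2$ contributes $\lesssim A^4\la_1$. The claim follows.
\end{proof}

\noindent{\bf Counting directions.}
For $a,a+se\in W^*$ we have
\[
\rho_*(a,a+se)\lesssim|Y(a+se)-Y(a)|+|s|\,w/R+1/n.
\]
For $2\le l\le l_*$, choose a shift $s_l$ that achieves at least half of the supremum defining $\omega_{l-1}$. By \eqref{ends} and \eqref{slope},
\[
\omega_{l-1}\lesssim\int_{W_{l-1}}|Y(a+s_le)-Y(a)|^2\,da+\omega_l+\la_1.
\]
The integral is the trace of the quadratic form in $\eta$ that appears in Claim \ref{flux}. Let $\eta_l$ be a top unit eigenvector of this form. Thin bands around $l_*$ equators cannot cover the sphere. So there is a fixed finite set of unit vectors that always contains some $\eta$ with $|\eta\cdot\eta_l|\gtrsim1$ for all $2\le l\le l_*$. For this $\eta$, each of the forms is comparable to its trace.

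Put $\tilde\omega_l=\omega_l+A^4\la_1$, and let $\mathcal L$ be the set of $l\in[2,l_*]$ with $\tilde\omega_{l-1}>C_2\tilde\omega_l$. If the constant $C_2$ is large enough, Claim \ref{flux}, applied with $\pm\eta$, shows that
\begin{equation}\label{gap}
T+\delta\tfrac wR\,e\eta^*\notin\G\qquad\text{whenever }l\in\mathcal L\text{ and }\delta_{l+1}<|\delta|\le\delta_l.
\end{equation}
The set $\mathcal L$ is large, because \eqref{sub} and \eqref{ends} give
\[
\frac1{\kappa_0}\lesssim\tilde\omega_0\le A^{1+\#\mathcal L}C_2^{l_*}\,\tilde\omega_{l_*}\lesssim A^{5+\#\mathcal L}\la_1.
\]

The data $(e,\eta,\mathcal L)$ take boundedly many values as $T$ ranges over $\G$. Consider the part of $\G$ with given data, and a line in the direction $e\eta^*$, parametrized by $\delta$. For $l\in\mathcal L$, \eqref{gap} shows that within any $A$-adic interval of length $\delta_l$ this part meets at most two of the $A$ subintervals. So its length on the line is $\lesssim(2/A)^{\#\mathcal L}\lesssim A^5\kappa_0\la_1$. Fubini's theorem gives \eqref{box}, and Lemma \ref{tiling} is proved.\qed

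\section{Combinatorial part.}\label{comb}

For $K\ge1$, let
\[
\A_j=\{a:f_i(a)\le K\text{ for all }0\le i\le j\},\qquad v_j=\E\pi\mu(\A_j).
\]
The sets $\A_j$ decrease, and $\A_j$ is a union of cells of generation $j$. The main estimate is the following.

\begin{prop}\label{surv}
We have $v_n\lesssim Kn^{9\e-1}$.
\end{prop}

We may assume that $K\le n^{1-2\e}$ and $v_n\ge1/n$. Then there is an interval $[j_1,j_2]\subset[0,n]$ of length $\gtrsim n/\log n$ with $v_{j_1}\le2v_{j_2}$. Put $v=v_{j_2}\ge v_n$.

Call a point $a\in\R^k$ \emph{central} in generation $j$ if its distance from the boundary of $I_j(a)$ is at least $2^{-j}/4$. Call it \emph{typical} if any $L$ consecutive generations in $[0,2n]$ include one in which it is central. For fixed $z$ and $T$, the binary digits of $\pi z$ are independent and fair. So $\pi z$ fails to be typical with probability $\lesssim n(1-2^{-k})^{L/2}$. Choose $L\asymp\log n$ so that this probability and $2^{-\beta L/8}$ are both at most $n^{-10}$. As before, $H=(k+2)L$.

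For $Q\in\D_i$, the \emph{groups} of $Q$ are the clusters of generation $i+H$ contained in $Q$. For $s\ge H$, let $N_{Q,s}(a)$ be the number of groups whose projections meet $I_{i+s}(a)$. This number does not increase with $s$, and it is at most $C2^{kH}$. Choose a constant $\nu_0$ with $(C2^{kH})^{1/\nu_0}\le n^\e$. Put $s_\nu=H+3L\nu$ and $D=s_{\nu_0}\asymp\log n$. Finally, define
\[
S_i(z)=\sum_{\nu=0}^{\nu_0-1}\ \sum_{s=s_\nu+L}^{s_\nu+2L-1}\frac{f_{Q_i(z)\setminus Q_{i+1}(z),\,i+s}(\pi z)}{N_{Q_i(z),s_\nu}(\pi z)}.
\]
This measures how heavily $z$ is overlapped by the other children of $Q_i(z)$. Proposition \ref{surv} will follow from two claims.

\begin{claim}\label{count}
We have
\[
\sum_{i=j_1}^{j_2-D}\E\int_{\pi^{-1}\A_{j_2}}S_i\,d\mu\lesssim Kv\log^4n.
\]
\end{claim}

\begin{claim}\label{shadow}
Let $i\le n$, and let $z,z'$ lie in different children of $Q\in\D_i$. If $\pi z$ is typical and $I_{i+D}(\pi z)=I_{i+D}(\pi z')$, then $\max(S_i(z),S_i(z'))\ge c_2n^{-\e}$, where $c_2>0$ is a constant.
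\end{claim}

\begin{proof}[Proof of Claim \ref{count}]
Fix one of the $\lesssim\log n$ pairs $(\nu,s)$ in the definition of $S_i$. For $j\ge i+s$, put
\[
\Sigma_{i,j}=\sum_{Q\in\D_i}\ \sum_{p,p'}\int_{\A_j}\frac{f_{p,j}f_{p',j}}{N_{Q,s_\nu}},
\]
where $(p,p')$ runs over ordered pairs of groups lying in different children of $Q$. The integral of the corresponding term of $S_i$ over $\pi^{-1}\A_{j_2}$ is at most $\Sigma_{i,i+s}$. So we must show that $\E\sum_i\Sigma_{i,i+s}\lesssim Kv\log^3n$.

Each pair of points of $E$ belongs to at most one pair $(p,p')$, for at most one $i$. Hence the sum of all the integrands, over all $i$, is at most $f_j^2$. In particular, $\E\sum_i\Sigma_{i,j_2}\le Kv$. The denominators are constant on cells of generation $j-L$, so the martingale property gives
\begin{multline*}
\Sigma_{i,j}-\Sigma_{i,j+1}=\sum_{Q}\sum_{p,p'}\int_{\A_j\setminus\A_{j+1}}\frac{f_{p,j+1}f_{p',j+1}}{N_{Q,s_\nu}}\\
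-\sum_Q\sum_{p,p'}\int_{\A_j}\frac{\Delta_jf_p\,\Delta_jf_{p'}}{N_{Q,s_\nu}}.
\end{multline*}
On $\A_j$ we have $f_{j+1}\le2^kK$. So the first terms, summed over $i$ and $j$, have expectation at most $2^kK(v_{j_1}-v_{j_2})\lesssim Kv$.

For the second terms, split $\A_{j-L}$ into cells $I$ of generation $j-L$. In each cell, and for each pair of groups, let $p$ be the one that projects more mass into $I$. On $\A_j$ the function $b_p$ from \eqref{bp} equals $\Delta_jf_p$. Hence
\begin{equation}\label{split}
\Bigl|\int_{I\cap\A_j}\Delta_jf_p\,\Delta_jf_{p'}\Bigr|\le\Bigl|\int_Ib_p\,\Delta_jf_{p'}\Bigr|+CK\mu\{z\in p':\pi z\in I\setminus\A_j\}.
\end{equation}
Only groups whose projections meet $I$ matter, and there are at most $N_{Q,s_\nu}$ of them. So, after division by $N_{Q,s_\nu}$, a sum over $p$ is bounded by the maximum over $p$.

In the first term on the right of \eqref{split}, split $p'$ into clusters $q\in\D_{j-L}$ and apply Lemma \ref{freeze}. After summing over all $i$ and $j$, the expected contribution is $\lesssim n^2Kn^{-10}$.

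In the second term, a point $z$ with $\pi z\in\A_{j-L}\setminus\A_j$ is charged $\lesssim K$ for each generation $i$ in which its group has a heavier partner. Put $m_i=f_{Q_i(z),j-L}(\pi z)$. This sequence does not increase with $i$, and $m_0\le K\le n$. A heavier partner in generation $i$ forces $m_i\ge2m_{i+H}$, and here $i+H\le j-L$. Consider each residue class modulo $H$ separately. We find that $z$ is charged at most $H\log_2(n/m_{j-L})$ times, which is $\lesssim\log^2n$ unless $m_{j-L}<n^{-10}$.

The exceptional points have mass $\lesssim n^{-10}$, because each cluster of generation $j-L$ projects into boundedly many cells of that generation. They are charged at most $n$ times. So the expected contribution of the second terms is
\[
\lesssim K\log^2n\sum_{j=j_1+L}^{j_2}(v_{j-L}-v_j)+n^2Kn^{-10}\lesssim Kv\log^3n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim \ref{shadow}]
Put $a=\pi z$ and write $N_s=N_{Q,s}(a)$. For $s\le D$ this number is the same at $\pi z'$. Since $N_D\ge1$, the choice of $\nu_0$ gives some $\nu<\nu_0$ with $N_{s_{\nu+1}}\ge n^{-\e}N_{s_\nu}$. Choose $s\in[s_\nu+L,s_\nu+2L)$ such that $a$ is central in generation $i+s$.

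Each group $p$ counted in $N_{s_{\nu+1}}$ has a point that projects at distance at least $2^{-i-s}/8$ from the boundary of $I_{i+s}(a)$, inside this cell. So a whole cluster of size $\asymp2^{-i-s}$ around that point projects into the cell, and $f_{p,i+s}(a)\gtrsim1$. One of the two children $Q_{i+1}(z)$, $Q_{i+1}(z')$ contains at most half of these groups. For the corresponding point, the term $(\nu,s)$ of $S_i$ is $\gtrsim n^{-\e}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{surv}]
Put $M=\lfloor n^{1-2\e}/K\rfloor$. The interval $[j_1,j_2-D]$ contains $\gtrsim n/(M\log n)$ disjoint blocks of $M$ consecutive generations. By Claim \ref{count}, one of these blocks, say $[i_0,i_0+M)$, satisfies
\[
\sum_{i_0\le i<i_0+M}\E\int_{\pi^{-1}\A_{j_2}}S_i\,d\mu\lesssim v\,n^{-2\e}\log^5n.
\]
Let $G$ be the set of $z$ such that $\pi z$ is a typical point of $\A_{j_2}$ and $S_i(z)<c_2n^{-\e}$ for all $i$ in this block. By Markov's inequality, $\E\mu(G)\ge v/2$.

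Let $z\ne z'$ be points of $G$ in the same cluster $B\in\D_{i_0}$, and let $\rho(z,z')=2^{-i}$. If $i\ge i_0+M$, then $|z-z'|\le C_02^{-i_0-M}$. Otherwise, Claim \ref{shadow} shows that $\pi z$ and $\pi z'$ lie in different cells of generation $i+D$. Since $\pi z$ is central in some generation between $i+D$ and $i+D+L$, we get $|\pi z-\pi z'|\ge2^{-i-D-L-2}$. In both cases,
\[
|z-z'|\le n^\alpha\bigl(|\pi_T(z-z')|+2^{-i_0-M}\bigr),
\]
with a constant $\alpha$. For each fixed $u$, apply Proposition \ref{graph} to the blow-up of each $B$. This gives $v\lesssim n^{7\e}/M\lesssim Kn^{9\e-1}$.
\end{proof}

We can now finish the proof of Theorem \ref{main}. By Doob's inequality, the set where $\max_{j\le n}f_j>n$ has measure $\lesssim1/n$, so we may discard it. Put $r_0=\lceil\log_2(n/c_1)\rceil+2$ and $n'=\lfloor n/r_0\rfloor$. For $0\le r<r_0$, let $K_r(a)$ be the maximum of $f_j(a)$ over $n-(r+1)n'\le j\le n-rn'$.

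Suppose that $f_n(a)\ge c_1$. Then $K_0(a)\ge c_1$, while every $K_r(a)$ is at most $n$. So the sequence $K_r(a)$ cannot more than double at every step. At the first step where it does not, we have $K_{r+1}\le2K_r$ and $K_r\ge c_1$. Hence $a$ belongs to one of the $\lesssim\log^2n$ sets
\[
\{K_{r+1}\le K,\ K_r>K/4\},\qquad K\in[2c_1,4n]\text{ a power of }2.
\]
The set $\{K_{r+1}\le K\}$ is a union of cells of generation $n-(r+1)n'$. By Doob's inequality again,
\[
|\{K_{r+1}\le K,\ K_r>K/4\}|\le\frac4K\,\pi\mu\{K_{r+1}\le K\}.
\]
Now use $f_{Q,j}\le f_j$, and apply Proposition \ref{surv}, with $n'$ in place of $n$, to the blow-up of each cluster $Q$ of generation $n-(r+2)n'$. The rescaled shift is again uniform modulo $\Z^k$. We obtain $\E\pi\mu\{K_{r+1}\le K\}\lesssim K(n')^{9\e-1}$. Summing over $r$ and $K$ gives
\[
\E|\{f_n\ge c_1\}|\lesssim n^{9\e-1}\log^3n.
\]
Since $\e$ is arbitrary, this proves \eqref{goal}.\qed

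\section{$h$-Hausdorff measures of the projections.}

Almost every projection of $E$ has dimension $k$ and zero volume. Theorem \ref{main} locates its size on the finer scale of the gauge functions $h_c(r)=r^k(\log\frac1r)^c$. For the four-corner set, the range $c<1/6$ of the next theorem was obtained in \cite{NPV}.

\begin{theorem}
Let $E$ be as in Theorem \ref{main}. For almost every $V\in G(d,k)$, the Hausdorff measure $\Hau_{h_c}(P_VE)$ is zero for all $c<1$ and infinite for all $c>1$.
\end{theorem}

\begin{proof}
By monotonicity it suffices to treat one $c$ at a time. Let $c<1$. Cover $\pi E$ by the cells of generation $n$ that meet it. There are $\lesssim2^{nk}|\pi E_n|$ of them, so the corresponding sum of values of $h_c$ has expectation $\lesssim n^{c+\e-1}$. This tends to zero if $\e<1-c$, and Fatou's lemma gives the first assertion.

The second assertion is the usual energy argument. Let $1<c'<c$ and $f_n^*=\max_{j\le n}f_j$. By Doob's $L^2$ inequality and \eqref{L2},
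\[
\E\pi\mu\{f_n^*>n^{c'}\}\le n^{-c'}\,\E\int f_n^*f_n\lesssim n^{1-c'}.
\]
These bounds are summable along $n=2^l$. So, for almost every $(T,u)$, the sequence $j^{-c'}f_j$, $j\ge1$, is uniformly bounded on a set of positive $\pi\mu$-measure. The mass distribution principle gives $\Hau_{h_{c'}}(\pi E)>0$, and hence $\Hau_{h_c}(\pi E)=\infty$.
\end{proof}

\end{document}
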